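\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\Hhyp}{\mathcal H^{\mathrm{hyp}}}
\newcommand{\LL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\trem}{\mathrm{trem}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\vre}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\df}{\,\stackrel{\mathrm{def}}{=}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[Horocycle orbit-closures on strata]{The strata of translation surfaces on which horocycles satisfy Ratner's orbit-closure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

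\begin{document}

\begin{abstract}
We determine the connected components of strata on which the horocycle flow satisfies the analogue of Ratner's orbit-closure theorem. If $2g-1$ is prime and $q\in\Hhyp(2g-2)$ has no horizontal saddle connections, we show that the horocycle orbit of $q$ has the same closure as its $\SL_2(\R)$-orbit. Thus it is dense unless $q$ is a lattice surface. In every other component of genus at least two, we use tremors to find a surface with no horizontal saddle connections for which the two closures differ.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ergodic theory describes typical orbits, but a problem in geometry or number theory usually concerns one particular orbit. Theorems which describe the closure of \emph{every} orbit are therefore especially useful. Margulis' solution of the Oppenheim conjecture \cite{Ma} rests on such a theorem for the space of lattices, and much of what is known about individual rational billiards rests on such a theorem for strata of translation surfaces.

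Let $G\df\SL_2(\R)$, let
\[
u_s\df\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
g_t\df\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad U\df\{u_s:s\in\R\},
\]
and let $B$ be the group generated by $U$ and $\{g_t\}$. Eskin, Mirzakhani and Mohammadi \cite{EM,EMM} proved that on a stratum, $\overline{Bq}=\overline{Gq}$ for every $q$, and that this set is an affine invariant submanifold. This paper concerns the corresponding question for the action of $U$, the horocycle flow. The model is the following result \cite{Ra}.

\begin{thm}[Ratner]
Let $\Gamma$ be a lattice in a connected Lie group $G'$. The closure of any orbit of a one-parameter Ad-unipotent subgroup on $G'/\Gamma$ is an orbit of a closed subgroup of $G'$.
\end{thm}

The horocycle flow preserves horizontal saddle connections and their lengths, so surfaces which have them must be set aside. We call the remaining surfaces \emph{saddle connection free}. We say that a connected component $\HH$ of a stratum of area-one surfaces has the \emph{Ratner property} if
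\[
\overline{Uq}=\overline{Gq}\quad\text{for every saddle connection free } q\in\HH .
\]

By Hedlund's theorem \cite{He}, the space of tori has this property. Rigidity theorems for the horocycle flow are known on certain rank one loci \cite{EMS,EMaMo,CW,BSW,CWY}, and the equality $\overline{Uq}=\overline{Gq}$ is known when $q$ lies on a closed geodesic \cite{HW}. For entire strata, the results have been negative. Chaika, Smillie and Weiss \cite{CSW} introduced tremor deformations, and used them to find horocycle orbit-closures of non-integer dimension in $\HH(1,1)$. Chaika, Khalil and Smillie \cite{CKS} showed that Ratner's equidistribution theorem fails in $\HH(2)$. We are not aware of a published proof of the Ratner property for any component of genus at least two.

\subsection{Main results}
We decide which components have the Ratner property. It turns out that there are infinitely many.

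\begin{thm}\label{thm: main}
Suppose $2g-1$ is prime, and let $q\in\Hhyp(2g-2)$ be saddle connection free. Then $\overline{Uq}=\overline{Gq}$. That is, either $q$ is a lattice surface and $Uq$ is dense in the closed orbit $Gq$, or $Uq$ is dense in $\Hhyp(2g-2)$.
\end{thm}

No Diophantine condition is imposed on the horizontal foliation, and the geodesic through $q$ may diverge. The second result shows that there are no further examples.

\begin{thm}\label{thm: converse}
Let $\HH$ be any other connected component of a stratum in genus $g\geq2$. There is a saddle connection free $q\in\HH$ such that the horizontally uniquely ergodic surfaces are not dense in $\overline{Uq}$. In particular $\overline{Uq}$ is not a $G$-orbit-closure, nor the closure of a real Rel translate of one.
\end{thm}

Thus, in genus $g\ge 2$, \emph{a component has the Ratner property if and only if it is $\Hhyp(2g-2)$ with $2g-1$ prime}. Primality enters the proof of Theorem \ref{thm: main} only through a theorem of Apisa \cite{Ap}, according to which every $G$-orbit in these components is closed or dense.

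\subsection{Horospherical planes}
Given a closed $U$-invariant set $X$, we consider the set $Z$ of limit points of $g_{-t}X$ as $t\to\infty$. It is $B$-invariant, so it is either the whole component or a finite union of closed $G$-orbits.

In the first case we must prove that $X$ is the whole component. The equidistribution theorems of \cite{EMM,F2} show that $g_{-t}X$ is nearly dense for many $t$, but give no information at the prescribed time $t=0$. Instead we look for affine planes in horospherical leaves which are entirely contained in $g_{-t}X$. Horocycles are such planes, of dimension one. A plane of dimension $j$ at a very early time gives enough freedom to make $j$ cylinders almost exactly vertical. At a later time of our choosing, these become almost horizontal, and their circumferences are free parameters. One more free parameter comes from the rest of the surface. This yields a horizontally periodic surface with $j+1$ rationally independent moduli, whose horocycle fills out a $(j+1)$-dimensional family of tremors. When the dimension reaches $g$, we find a dense $B$-orbit in $X$. The scheme is inspired by Margulis' method of enlarging invariant sets \cite{Ma} and by Wright's use of horocycles to create cylinders \cite{Wr}. The closest earlier result is the density of expanding twist tori at all times, proved by Chaika and Khalil \cite{CK}.

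In the second case, long horocycles in $X$ follow a closed $G$-orbit. During an excursion into a cusp, the displacement from the closed orbit is governed by a quadratic polynomial. We use this to show that the displacement stays bounded, and then that it vanishes.

\subsection{More detailed results}
Theorem \ref{thm: main} will be deduced from a statement about all closed invariant sets.

\begin{thm}\label{thm: closed sets}
Suppose $2g-1$ is prime and $X\varsubsetneq\Hhyp(2g-2)$ is closed and $U$-invariant. There are $\ell>0$ and a finite union $Z$ of closed $G$-orbits, such that each $q\in X$ satisfies one of the following:
\begin{itemize}
\item[(a)] $q$ has a horizontal saddle connection of length at most $\ell$;
\item[(b)] $q\in Z$;
\item[(c)] the orbit $Uq$ is periodic.
\end{itemize}
\end{thm}

Case (c) is needed because of tremors of long closed horocycles in $Z$, as in \cite{CKS}. We do not classify the orbit-closures which arise in case (a).

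Theorem \ref{thm: main} has the following consequence, in the spirit of the Oppenheim conjecture. It contrasts with the fact that the cylinders on a lattice surface have only finitely many areas.

\begin{cor}\label{cor: areas}
Let $q$ be as in Theorem \ref{thm: main}, and suppose it is not a lattice surface. For any $\vre>0$, the areas of those cylinders on $q$ whose core curves have vertical holonomy in $(-\vre,\vre)$ are dense in $[0,1]$.
\end{cor}

\section{Basics}\label{sec: basics}
We fix notation and state the results which we will use. For background see \cite{MT} and \cite[\S2]{CSW}. Surfaces have area one and no marked points. \textbf{In \S\S\ref{sec: basics}--\ref{sec: cylinders}, $\HH=\Hhyp(2g-2)$ with $2g-1$ prime.}

\subsection{Period coordinates}
Let $M_q$ be the surface corresponding to $q$. It has one zero, so saddle connections are closed loops and all periods are absolute. It has no nontrivial translation automorphism, since a cyclic cover cannot be branched over exactly one point. Hence $\HH$ is a manifold.

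Write $H^1=H^1(M_q;\R)$ and $\hol_q=(x_q,y_q)$, where $x_q,y_q\in H^1$ are the classes of $dx$ and $dy$. Let $\omega$ be the cup product, so that $\omega(x_q,y_q)=1$. We identify the cohomology groups of nearby surfaces, and those of $q$ and $hq$ for $h\in G$, in the usual way.

For $v\in H^1(M_q;\R^2)$, let $q+v$ be the endpoint of the path starting at $q$ with periods $\hol_q+tv$, $0\le t\le1$, provided this path exists in the stratum of surfaces of arbitrary area. If $q+v$ is defined then so is $hq+hv$, and it equals $h(q+v)$. For $w\in H^1$ we abbreviate $q+(w,0)$ to $q+w$. Thus $u_sq=q+sy_q$.

Let $K_\vre\subset\HH$ be the compact set of surfaces having no saddle connection shorter than $\vre$.

\subsection{Cylinders and twist tori}\label{subsec: tori}
Cylinders are taken to be maximal. We use one symbol for a cylinder and for the homology class of its oriented core curve. The \emph{modulus} of a cylinder is its area divided by the square of its circumference. Parallel cylinders are linearly independent in homology, because a saddle connection crossing one of them is a closed loop which misses the others.

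A cylinder on $q$ persists on nearby surfaces, with continuously varying area. Conversely, if $q_n\to q$, then cylinders on $q_n$ with bounded circumference and with area bounded below are, along a subsequence, the continuations of a cylinder on $q$.

Let $p$ be horizontally periodic, with cylinders $\alpha_i$ of moduli $m_i$. Define $\alpha_i^*\in H^1$ by $\omega(w,\alpha_i^*)=w(\alpha_i)$. The \emph{twist torus} of $p$ is
\[
\TT(p)\df\{p+w: w\in\spa(\alpha_i^*)\}.
\]
Measuring twists as fractions of a full Dehn twist, the $U$-action on $\TT(p)$ is the linear flow with speeds $m_i$. Therefore
\begin{equation}\label{eq: subtorus}
\overline{Up}=\{p+w:w\in W\},\qquad \dim W=\dim_\Q\spa_\Q(m_i),
\end{equation}
where $W\subset\spa(\alpha_i^*)$ is an isotropic subspace containing $y_p$. Changing the marking of $u_sp$ by $n_i=sm_i+O(1)$ Dehn twists in each $\alpha_i$ brings it to a fixed compact set of marked surfaces. The effect on cohomology is
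\begin{equation}\label{eq: monodromy}
w\mapsto w-\sum_i n_i\,w(\alpha_i)\,\alpha_i^*.
\end{equation}
We set $Nw\df\sum_i m_i\,w(\alpha_i)\,\alpha_i^*$. Then
\begin{equation}\label{eq: definite}
N^2=0\qquad\text{and}\qquad \omega(w,Nw)=\sum_i m_i\,w(\alpha_i)^2 .
\end{equation}

For odd $m$, the \emph{staircase} $O_m$ is the square-tiled surface with squares indexed by $\Z/m\Z$, in which square $1-k$ is to the right of square $k$, and square $-k$ is above it. Up to scaling, $O_{2g-1}$ belongs to $\Hhyp(2g-2)$. It has $g$ rows and $g$ columns. Their core curves form a chain, and hence a basis of homology.

\subsection{The action of $G$}
By \cite[Thms.~2.1 and 2.2]{EMM}, a closed $B$-invariant set is a finite union of $G$-orbit-closures. By \cite[Cor.~1]{Ap}, each $G$-orbit in $\HH$ is closed or dense. Together these give:

\begin{thm}[Eskin--Mirzakhani--Mohammadi, Apisa]\label{thm: B}
A closed $B$-invariant subset of $\HH$ is either $\HH$ or a finite, possibly empty, union of closed $G$-orbits.
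\end{thm}

The orbit $Gq$ is closed exactly when $q$ is a lattice surface (a theorem of Smillie, see \cite{SW}). By \cite{Ve}, on a lattice surface the direction of any saddle connection is periodic, with commensurable moduli. Also by \cite{Ve}, any surface with a periodic $U$-orbit is horizontally periodic.

Let $H^1_0(q)$ be the $\omega$-orthogonal complement of $\spa(x_q,y_q)$, and let $\|\cdot\|_q$ be the Hodge norm. Forni \cite[\S2]{F1} showed that there is a continuous function $\lambda:\HH\to[0,1)$ such that
\begin{equation}\label{eq: Forni}
\left|\frac{d}{dt}\log\|w\|_{g_tq}\right|\le\lambda(g_tq)\qquad\text{for } 0\neq w\in H^1_0(q).
\end{equation}

\subsection{Nondivergence}
The following is a special case of \cite[Thm.~6.3]{MW}.

\begin{thm}[Minsky--Weiss]\label{thm: MW}
For each $\rho>0$ there is $\vre=\vre(\rho)>0$ with the following property. Let $q\in\HH$ and let $I$ be a compact interval. If each saddle connection of $q$ has length at least $\rho$ on $u_sq$ for some $s\in I$, then $u_sq\in K_\vre$ for a set of $s\in I$ of measure at least $|I|/2$.
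\end{thm}

Smillie and Weiss \cite{SW} proved that every horocycle orbit-closure contains a horizontally periodic surface. We need a uniform version.

\begin{lem}\label{lem: uniform SW}
For each $\vre>0$ there is $\vre'>0$ such that for any $q\in K_\vre$, the set $\overline{Uq}\cap K_{\vre'}$ contains a horizontally periodic surface.
\end{lem}

\begin{proof}
Assume $\vre\le1$. Let $r(q)\le 2g$ be the dimension of the span in homology of the horizontal saddle connections. By iteration, it suffices to show that if $q$ is not horizontally periodic then some $q'\in\overline{Uq}\cap K_{\vre_1}$ has $r(q')>r(q)$, where $\vre_1$ depends only on $\vre$.

The horizontal flow has a minimal component, so there are saddle connections with nonzero vertical holonomies tending to zero. Let $s_n$ be the time at which the $n$-th of them is vertical. Among the non-horizontal saddle connections of length at most $1$ on $u_{s_n}q$, let $\gamma_n$ minimize $|y_q(\gamma_n)|$. Then $y_q(\gamma_n)\to0$. The interval
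\[
I_n\df\{s:|x_q(\gamma_n)+sy_q(\gamma_n)|\le1\}
\]
contains $s_n$ and has length $2/|y_q(\gamma_n)|$. A saddle connection $\gamma$ which is shorter than $\vre$ throughout $I_n$ would satisfy $|y_q(\gamma)|<|y_q(\gamma_n)|$. By minimality it would be horizontal, contrary to $q\in K_\vre$. So Theorem \ref{thm: MW} gives $s_n'\in I_n$ with $q_n\df u_{s_n'}q\in K_{\vre_1}$. We may assume $q_n\to q'$.

On $q_n$, the horizontal saddle connections and $\gamma_n$ have bounded length. Along a subsequence their homology classes are constant, and they converge to chains of horizontal saddle connections on $q'$. The class $y_{q_n}$ vanishes on the former and not on $\gamma_n$. Hence $r(q')>r(q)$.
\end{proof}

\section{Backward limit sets}
Let $X\subset\HH$ be closed and $U$-invariant. Define
\[
X_t\df g_{-t}X,\qquad Z(X)\df\bigcap_{T>0}\overline{\bigcup_{t\ge T}X_t}.
\]
Each $X_t$ is closed and $U$-invariant, and $Z(X)$ is closed and $B$-invariant. We will prove the following two statements.

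\begin{prop}\label{prop: dense}
If $Z(X)=\HH$ then $X=\HH$.
\end{prop}

\begin{prop}\label{prop: trapped}
If $Z=Z(X)$ is a finite union of closed $G$-orbits, then the conclusion of Theorem \ref{thm: closed sets} holds.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: closed sets} and Corollary \ref{cor: areas}, assuming Propositions \ref{prop: dense} and \ref{prop: trapped}]
Theorem \ref{thm: closed sets} is immediate from Theorem \ref{thm: B} and the two propositions.

Let $q$ be saddle connection free and suppose $X=\overline{Uq}$ is not $\HH$. Cases (a) and (c) of Theorem \ref{thm: closed sets} are impossible for $q$. So $Gq$ is closed and $Uq$ is not periodic, and $\overline{Uq}=Gq$ by \cite{He}.

Finally, for each $a\in(0,1)$, changing the heights of the rows of a staircase gives a surface in $\HH$ with a horizontal cylinder of area $a$. Nearby surfaces have a cylinder with small vertical holonomy and with area close to $a$. Both quantities are $U$-invariant, and the corollary follows.
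\end{proof}

\section{Growing horospherical planes}
In this section we prove Proposition \ref{prop: dense}.

\subsection{Planes and their limits}

\begin{dfn}
A \emph{$j$-plane} in a set $Y\subset\HH$ is a pair $(q,\Pi)$, where $\Pi\subset H^1(M_q;\R)$ is a $j$-dimensional isotropic subspace containing $y_q$, and $q+w$ is defined and belongs to $Y$ for all $w\in\Pi$.
\end{dfn}

If $(q,\Pi)$ is a $j$-plane in $Y$ then so is $(q+w,\Pi)$ for $w\in\Pi$, and $(bq,\Pi)$ is a $j$-plane in $bY$ for $b\in B$.

Let $\Lambda_j$ be the set of limits, in the Grassmann bundle over $\HH$, of $j$-planes in $X_{t_n}$ with $t_n\to\infty$. Let $Z_j$ be its projection to $\HH$. The set $\Lambda_j$ is closed and $B$-invariant. So is $Z_j$, because the fibers are compact. Since $X$ is $U$-invariant, $Z_1=Z(X)$.

\begin{lem}\label{lem: spread}
If $j\ge2$ and $\Lambda_j\neq\varnothing$, then $Z_j=\HH$.
\end{lem}

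\begin{proof}
If $(q,\Pi)\in\Lambda_j$ then $q+w\in Z_j$ for all small $w\in\Pi$. The only vectors $(w,0)$ tangent to $Gq$ are those with $w\in\R y_q$. So $Z_j$ is not a finite union of closed orbits, and Theorem \ref{thm: B} applies.
\end{proof}

We now fix a convenient surface. Let $\alpha_1,\dots,\alpha_g$ be the rows of $O_{2g-1}$, and let $\beta_1,\dots,\beta_g$ be its columns, oriented upward. Give the columns generic widths, keep all rows of equal height, and rescale to area one. We obtain $p_*\in\HH$ for which each of the following three $g$-tuples is rationally independent: the circumferences of the rows, the moduli of the rows, and the moduli of the columns. Let
\[
L\df\spa(\alpha_i^*)=\{w\in H^1:w(\alpha_i)=0\text{ for all }i\}.
\]
The functionals $w\mapsto w(\beta_i)$ are coordinates on $L$.

\begin{lem}\label{lem: position}
Suppose $1\le j\le g$ and $Z_j=\HH$. After renumbering the $\beta_i$, there is $(p,\Pi)\in\Lambda_j$, with $p$ close to $p_*$, such that:
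\begin{itemize}
\item[(i)] $w\mapsto(w(\beta_1),\dots,w(\beta_j))$ is an isomorphism $\Pi\to\R^j$;
\item[(ii)] the vertical cylinders of $p$ are exactly $\beta_1,\dots,\beta_j$;
\item[(iii)] if $j<g$ their total area is less than $1$, and if $j=g$ then $p=p_*$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $(p_*,\Pi_0)\in\Lambda_j$ and write $\Pi_0=(\Pi_0\cap L)\oplus\Pi_1$. Let $N$ be the operator associated with the rows of $p_*$. For nonzero $w\in\Pi_1$ we have $\omega(w,Nw)>0$ by \eqref{eq: definite}, so $Nw\notin\Pi_0$ because $\Pi_0$ is isotropic. Hence
\[
\Pi\df(\Pi_0\cap L)\oplus N\Pi_1
\]
is a $j$-dimensional subspace of $L$.

Let $p\in\TT(p_*)$. The moduli of the rows are rationally independent, so $u_{s_n}p_*\to p$ for some $s_n\to\infty$. The corresponding maps \eqref{eq: monodromy} fix $L$ pointwise, and after division by $-s_n$ they converge to $N$. Thus $u_{s_n}(p_*,\Pi_0)\to(p,\Pi)$. We conclude that $(p,\Pi)\in\Lambda_j$ for \emph{every} $p\in\TT(p_*)$.

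Since $\Pi\subset L$, we can renumber so that (i) holds. Take $p=p_*+w$, where $w\in L$ is small, $w(\beta_i)=0$ for $i\le j$, and the numbers
\[
x_p(\alpha_1),\dots,x_p(\alpha_g),\ x_p(\beta_{j+1}),\dots,x_p(\beta_g)
\]
are rationally independent. The cylinders $\beta_1,\dots,\beta_j$ are vertical on $p$. Any vertical cylinder is annihilated by $x_p$, and so lies in their span. Since parallel cylinders are independent, we get (ii). If these cylinders fill $M_p$ then $x_p\in\spa(\beta_1^*,\dots,\beta_j^*)$. Then $x_p$ vanishes on all the $\beta_i$, which forces $j=g$. If $j=g$ then $w=0$.
\end{proof}

\subsection{Gaining one modulus}

\begin{lem}\label{lem: modulus}
For each $\vre>0$ there is $\vre'>0$ with the following property. Let $Y$ be closed and $U$-invariant, and let $q_n\in Y\cap K_\vre$ converge to $q$. Let $\beta_0,\dots,\beta_j$ be horizontal cylinders on $q$. Suppose that the moduli of $\beta_1,\dots,\beta_j$ are rationally independent, and that
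\begin{equation}\label{eq: tilt}
y_{q_n}(\beta_0)\neq0,\qquad \frac{y_{q_n}(\beta_i)}{y_{q_n}(\beta_0)}\to0\quad(1\le i\le j).
\end{equation}
Then there is a $(j+1)$-plane $(q',\Pi')$ in $Y$ with $q'\in K_{\vre'}$.
\end{lem}

\begin{proof}
Orient $\beta_0$ so that $c\df x_q(\beta_0)>0$. For $\tau\in[0,1]$ let
\[
q_n(\tau)\df u_{\tau/y_{q_n}(\beta_0)}\,q_n\in Y.
\]
By Theorem \ref{thm: MW}, $q_n(\tau)\in K_{\vre_1}$ for a set of $\tau$ of measure at least $1/2$, where $\vre_1$ depends only on $\vre$. Hence for uncountably many $\tau$, the sequence $q_n(\tau)$ has a limit point $q(\tau)\in Y\cap K_{\vre_1}$.

The $\beta_i$ give rise to horizontal cylinders on $q(\tau)$ with the same areas as on $q$. By \eqref{eq: tilt}, the circumference of $\beta_0$ is now $c+\tau$, and the other circumferences are unchanged. For all but countably many $\tau$, the $j+1$ moduli are therefore rationally independent. Fix such a $\tau$. All surfaces in $\overline{Uq(\tau)}$ have horizontal cylinders with these moduli. Now apply Lemma \ref{lem: uniform SW} and \eqref{eq: subtorus}.
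\end{proof}

\subsection{The inductive step}
Suppose $Z_j=\HH$, and let $(p,\Pi)$ be as in Lemma \ref{lem: position}. Choose $t_n\to\infty$ and $j$-planes $(p_n,\Pi_n)$ in $X_{t_n}$ converging to $(p,\Pi)$. By (i), we can move $p_n$ along its plane, by an amount tending to zero, so that
\begin{equation}\label{eq: vertical}
x_{p_n}(\beta_i)=0\qquad(1\le i\le j).
\end{equation}
We keep this notation for the rest of the section.

\begin{prop}\label{prop: step}
If $1\le j<g$ and $Z_j=\HH$, then $Z_{j+1}=\HH$.
\end{prop}

\begin{proof}
Fix $t\in\R$. We will find a $(j+1)$-plane in $X_t$ based in a compact set which does not depend on $t$. Letting $t\to\infty$ then shows that $\Lambda_{j+1}\ne\varnothing$, and Lemma \ref{lem: spread} finishes the proof.

\medskip
\textbf{Step 1. Making $j$ cylinders horizontal, with free circumferences.}
Let $T=T_n\df t_n-t$. For $\xi\in\R^j$, let $p_n(\xi)$ be the point $p_n+w$, $w\in\Pi_n$, at which $\beta_i$ has horizontal holonomy $e^{-T}\xi_i$ for $1\le i\le j$. Then $p_n(\xi)\to p$, uniformly for bounded $\xi$. Let
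\[
q_n(\xi)\df g_T\,p_n(\xi)\in X_t,\qquad b_n\df\big(y_{p_n}(\beta_1),\dots,y_{p_n}(\beta_j)\big).
\]
The vectors $b_n$ are bounded and have positive entries. On $q_n(\xi)$, the cylinder $\beta_i$ has holonomy $(\xi_i,O(e^{-T}))$, and its area tends to its area $A_i$ on $p$. Since $y_{p_n}\in\Pi_n$, we have
\[
q_n(\xi+\tau b_n)=u_{\tau e^{T}}\,q_n(\xi).
\]

\medskip
\textbf{Step 2. Staying in a compact set.}
Choose $\rho>0$ so that $p\in K_{4\rho}$, and let $\xi\in[1,2]^j$. Suppose a saddle connection is shorter than $\rho$ on $u_sq_n(\xi)$ for all $s\in[0,e^T]$. Its holonomy $(x,y)$ on $q_n(\xi)$ satisfies $|x|<\rho$ and $|y|<2\rho e^{-T}$. Its length on $p_n(\xi)$ is then less than $3\rho$, which is impossible for large $n$.

By Theorem \ref{thm: MW}, $q_n(\xi+\tau b_n)\in K_\vre$ for at least half of the $\tau\in[0,1]$, where $\vre=\vre(\rho)$ does not depend on $t$. By Fubini's theorem there is $C$ such that for all large $n$, the set
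\[
\{\xi\in[1,C]^j:q_n(\xi)\in K_\vre\}
\]
has measure at least $1/2$. So we can choose $\xi$ which lies in infinitely many of these sets, and for which the numbers $A_i/\xi_i^2$ are rationally independent. Along a subsequence, $q_n\df q_n(\xi)$ lies in $K_\vre$ and converges to some $q\in X_t$. On $q$, the cylinders $\beta_1,\dots,\beta_j$ are horizontal and have rationally independent moduli.

\medskip
\textbf{Step 3. Finding one more cylinder.}
Suppose first that $q$ is horizontally periodic. Since $\sum A_i<1$, it has another horizontal cylinder $\beta_0$. This cylinder persists on $q_n$, and on $p_n(\xi)$ its holonomy is
\[
\big(O(e^{-T}),\ e^Ty_{q_n}(\beta_0)\big).
\]
If the second coordinate were bounded along a subsequence, we would obtain a vertical cylinder on $p$ other than $\beta_1,\dots,\beta_j$, contrary to Lemma \ref{lem: position}(ii). So $e^T|y_{q_n}(\beta_0)|\to\infty$. This gives \eqref{eq: tilt}, and Lemma \ref{lem: modulus} applies with $Y=X_t$.

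Now suppose that $q$ is not horizontally periodic. By Lemma \ref{lem: uniform SW} there are $q_n'\in Uq$ converging to a horizontally periodic $q'\in K_{\vre'}$, where $\vre'$ depends only on $\vre$. The cylinders $\beta_1,\dots,\beta_j$ are exactly horizontal on $q_n'$, and along a subsequence they converge to cylinders of $q'$. The continuations to $q_n'$ of the horizontal cylinders of $q'$ have total area tending to $1$. On the other hand, the horizontal cylinders of $q_n'$ have a fixed total area less than $1$. So along a subsequence, some horizontal cylinder $\beta_0$ of $q'$ has $y_{q_n'}(\beta_0)\neq0$. Lemma \ref{lem: modulus} applies to the sequence $q_n'\in K_{\vre'/2}$.

In both cases the resulting compact set depends only on $p$.
\end{proof}

\subsection{Finding a $B$-orbit}

\begin{proof}[Proof of Proposition \ref{prop: dense}]
We are given that $Z_1=\HH$, so $Z_g=\HH$ by Proposition \ref{prop: step}. Take $p_n\in X_{t_n}$ with $p_n\to p_*$, satisfying \eqref{eq: vertical} with $j=g$. The vertical saddle connections of $p_*$ do not cross the $\beta_i$, so their classes lie in the Lagrangian subspace spanned by the $\beta_i$. They are therefore vertical on $p_n$. Thus $p_n$ is vertically periodic, with cylinders $\beta_1,\dots,\beta_g$.

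Let $r$ be the rotation by $\pi/2$, and write $p_n=rp_n'$ and $p_*=rp'$. The surfaces $p_n'\to p'$ are horizontally periodic. Their vectors of moduli satisfy $\mathbf m_n\to\mathbf m$, and $\mathbf m$ has rationally independent entries. We use the identity
\begin{equation}\label{eq: Bruhat}
g_t\,u_{ae^{-t}}\,r=\begin{pmatrix}a&0\\e^{-t}&1/a\end{pmatrix}u_{-e^t/a},
\end{equation}
which is familiar from the study of short pieces of closed horocycles; see for instance \cite{St}.

Fix $a>0$ and $\delta>0$. The linear flow on $\R^g/\Z^g$ with speed $\mathbf m$ is minimal. So there is $R$ such that every orbit segment of duration $R$ comes within $\delta/2$ of the origin. For large $n$, the same holds for the speed $\mathbf m_n$, with $\delta$ in place of $\delta/2$. Choose $\sigma_n\in[e^{t_n}/a,\,e^{t_n}/a+R]$ with $\sigma_n\mathbf m_n$ within $\delta$ of $\Z^g$, and let $a_n\df e^{t_n}/\sigma_n$. Then $a_n\to a$, and by \eqref{eq: Bruhat},
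\[
\begin{pmatrix}a_n&0\\e^{-t_n}&1/a_n\end{pmatrix}u_{-\sigma_n}p_n'=g_{t_n}u_{a_ne^{-t_n}}\,p_n\in X .
\]
Letting $n\to\infty$ and then $\delta\to0$, we get $g_{\log a}\,p'\in X$. Since $a$ was arbitrary, $Bp'\subset X$. The moduli of $p'$ are incommensurable, so it is not a lattice surface. By Theorem \ref{thm: B}, $\overline{Bp'}=\HH$.
\end{proof}

\section{Horocycles near closed orbits}
In this section we prove Proposition \ref{prop: trapped}. Throughout, $Z$ is a finite union of closed $G$-orbits, and hence a closed submanifold of $\HH$.

\subsection{The normal bundle}
A \emph{normal vector} is a pair $(z,v)$, where $z\in Z$ and $v=(v_x,v_y)$ with $v_x,v_y\in H^1_0(z)$. We give $v$ the Hodge norm. Let $\Phi(z,v)$ be the surface $z+v$, rescaled to have area one. Then $\Phi$ parameterizes a tubular neighborhood of $Z$. Wherever it is defined we have
\begin{equation}\label{eq: equivariance}
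\Phi(hz,hv)=h\,\Phi(z,v)\qquad(h\in G),
\end{equation}
whether or not $hv$ is small.

Suppose $z$ is horizontally periodic, and choose $\tau>0$ with all $\tau m_i\in\Z$. By \eqref{eq: monodromy}, $u_{k\tau}(z,v)=(z,P_v(k\tau))$ for $k\in\Z$, where
\begin{equation}\label{eq: polynomial}
P_v(\sigma)\df\big((1-\sigma N)(v_x+\sigma v_y),\ (1-\sigma N)v_y\big).
\end{equation}
It follows that
\begin{equation}\label{eq: comparable}
\|u_\sigma v\|_{u_\sigma z}\asymp\|P_v(\sigma)\|_z\qquad(\sigma\in\R),
\end{equation}
with constants depending only on $z$.

For a cylinder $\alpha$ on any $z\in Z$, define
\[
\Delta_\alpha(v)\df\det\big(\hol_z(\alpha),v(\alpha)\big).
\]
This number is unchanged by the action of $G$. It vanishes when $v$ preserves the direction of $\alpha$ to first order. The following will be proved in \S\ref{sec: cylinders}.

\begin{prop}\label{prop: detect}
If $(z,v)$ is a normal vector and $\Delta_\alpha(v)=0$ for every cylinder $\alpha$ on $z$, then $v=0$.
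\end{prop}

\subsection{Excursions into cusps}
Choose a horizontally periodic surface $p_i$ for each of the finitely many cusps of $Z$. Every horizontally periodic surface in $Z$ then lies in some $\pm Bp_i$. Let $e_1=(1,0)$, and let $\vre=\vre(1)$ be as in Theorem \ref{thm: MW}. For $c>0$ the set
\[
K\df Z\sm\bigcup_i\{hp_i:\ h\in G,\ \|he_1\|<c\}
\]
is compact. We fix $c$ small enough that the following hold:
\begin{itemize}
\item the interior of $K$ in $Z$ contains $Z\cap K_\vre$;
\item if $hp_i=h'p_{i'}$ and both $he_1$ and $h'e_1$ are shorter than $3c$, then $h'e_1=\pm he_1$.
\end{itemize}

Suppose $z=hp_i$, where $he_1=(\xi,\eta)$ and $0<|\eta|\le c$. The horocycle through $z$ makes an excursion toward the $i$-th cusp. On the two sides of this excursion are the intervals
\[
W_\pm\df\{s:\ \pm(\xi+s\eta)\in[c,2c]\}.
\]
By the choice of $c$, we have $u_sz\in K$ for $s\in W_\pm$.

\begin{lem}\label{lem: excursion}
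There is $C\ge1$, depending only on $Z$, the $p_i$ and $c$, such that for any normal vector $(z,v)$ with $z$ as above, the numbers $S_\pm\df\sup_{s\in W_\pm}\|u_sv\|_{u_sz}$ satisfy:
\begin{itemize}
\item[(i)] $C^{-1}S_-\le S_+\le CS_-$;
\item[(ii)] $|\Delta_\alpha(v)|\le C\,y_z(\alpha)^2\,S_+$ for each cylinder $\alpha$ on $z$ parallel to $he_1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $(\eta,\zeta)$ be the bottom row of $h$, and let $a=\xi+s\eta$. Then
\[
u_sh=\begin{pmatrix}a&0\\ \eta&1/a\end{pmatrix}u_\sigma,\qquad\text{where } \sigma=\frac\zeta\eta-\frac1{a\eta}.
\]
For $s\in W_\pm$, the first factor lies in a fixed compact subset of $G$. Let $v'\df h^{-1}v$, a normal vector at $p_i$. By \eqref{eq: comparable}, $S_\pm$ is comparable to the supremum, over $\theta\in\pm[1/(2c),1/c]$, of the norm of the polynomial
\[
\theta\mapsto P_{v'}\big((\zeta-\theta)/\eta\big).
\]
This polynomial has degree at most two. All norms on the space of such polynomials are equivalent, which gives (i).

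For the same reason, the coefficient of $\theta^2$ is $O(S_+)$. By \eqref{eq: polynomial} this means $\|Nv'_y\|=O(\eta^2S_+)$. The classes dual to the horizontal cylinders of $p_i$ are independent, so $v_y'(\alpha)=O(\eta^2S_+)$ for each such cylinder $\alpha$. Let $c_\alpha$ be its circumference on $p_i$, which takes one of finitely many values. Then $\Delta_\alpha(v)=c_\alpha v'_y(\alpha)$ and $y_z(\alpha)=c_\alpha\eta$, and (ii) follows.
\end{proof}

\subsection{Bounded displacement}

\begin{proof}[Proof of Proposition \ref{prop: trapped}]
\textbf{Step 1. A gap for the displacement.}
Choose $\delta_1>0$ such that the normal vectors over $K$ of length at most $\delta_1$ lie in the tubular neighborhood of $Z$. Let $\delta_0\df\delta_1/(2C)$. The sets
\begin{gather*}
\{\Phi(z,v):z\in K,\ \delta_0\le\|v\|\le\delta_1\},\\
K_\vre\sm\{\Phi(z,v):z\in\operatorname{int}K,\ \|v\|<\delta_0\}
\end{gather*}
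are compact and disjoint from $Z=Z(X)$. So there is $t_0$ for which $Y\df X_{t_0}$ misses both of them.

Properties (b) and (c) of Theorem \ref{thm: closed sets} are $B$-invariant. Taking $\ell=e^{t_0}$, it thus suffices to prove that one of them holds for each $q\in Y$ which has no horizontal saddle connection shorter than $1$. Such a $q$ satisfies the hypothesis of Theorem \ref{thm: MW}, with $\rho=1$, on every sufficiently long interval containing $0$. Replacing $q$ by a point of $Uq$, we may assume that $q\in K_\vre$. Then $q=\Phi(z,v)$ with $z\in K$ and $\|v\|<\delta_0$. By \eqref{eq: equivariance},
\begin{equation}\label{eq: gap}
u_sz\in K\ \implies\ \|u_sv\|_{u_sz}\notin[\delta_0,\delta_1].
\end{equation}

\medskip
\textbf{Step 2. The displacement stays small.}
We claim that
\begin{equation}\label{eq: small}
u_sz\in K\ \implies\ \|u_sv\|_{u_sz}<\delta_0 .
\end{equation}
By \eqref{eq: gap} and continuity, the inequality propagates along any interval on which $u_sz\in K$.

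Each component $J$ of $\{s:u_sz\notin K\}$ has the form $\{s:\|u_she_1\|<c\}$, where $z=hp_i$. In the notation above $|\eta|<c$, and $\eta\ne0$ because $0\notin J$. The intervals $W_\pm$ are joined to the two endpoints of $J$ by intervals on which $u_sz\in K$. They have length at least $1$, so the components $J$ do not accumulate. If $\|u_sv\|<\delta_0$ on one of $W_\pm$, then by Lemma \ref{lem: excursion}(i), $\|u_sv\|<\delta_1$ on the other. By \eqref{eq: gap}, it is less than $\delta_0$ there too. So the inequality propagates across $J$, and \eqref{eq: small} follows.

\medskip
\textbf{Step 3. The periodic case.}
If $z$ is horizontally periodic, \eqref{eq: small} shows that the polynomial $P_v$ is bounded on $\tau\Z$, and hence constant. So $u_\tau(z,v)=(z,v)$ and $u_\tau q=q$. This is (c).

\medskip
\textbf{Step 4. The aperiodic case.}
Otherwise $z$ has no horizontal cylinder, and its backward geodesic does not diverge into a cusp. Choose $t_n\to\infty$ with $z_n\df g_{-t_n}z\to z_\infty\in Z$. By Proposition \ref{prop: detect} and continuity, there are $\kappa>0$ and a finite set $\mathcal A$ of cylinders on $z_\infty$, such that for all large $n$ and all normal vectors $(z_n,v')$,
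\[
\max_{\alpha\in\mathcal A}|\Delta_\alpha(v')|\ge\kappa\|v'\|_{z_n}.
\]
The continuation of $\alpha\in\mathcal A$ to $z_n$ corresponds under $g_{t_n}$ to a cylinder on $z$ whose vertical holonomy is nonzero and $O(e^{-t_n})$. For large $n$, Lemma \ref{lem: excursion}(ii) applies to this cylinder, and $S_+\le\delta_0$ by \eqref{eq: small}. Since $\Delta_\alpha$ is $G$-invariant, we obtain
\[
\|g_{-t_n}v\|_{z_n}=O(e^{-2t_n}).
\]
Now \eqref{eq: Forni} gives
\begin{align*}
\|v\|_z&\le\exp\Big(t_n+\int_0^{t_n}\lambda(g_{-t}z)\,dt\Big)\,\|g_{-t_n}v\|_{z_n}\\
&=O\Big(\exp\Big(-\int_0^{t_n}\big(1-\lambda(g_{-t}z)\big)\,dt\Big)\Big).
\end{align*}
The last integral tends to infinity, because $\lambda<1$ and $g_{-t}z$ spends an infinite amount of time in a compact set. So $v=0$ and $q=z\in Z$. This is (b).
\end{proof}

\section{Cylinders on hyperelliptic surfaces}\label{sec: cylinders}
We will deduce Proposition \ref{prop: detect} from the following fact. Related uses of the hyperelliptic involution to produce cylinders can be found in \cite{Ng,Li}.

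\begin{prop}\label{prop: span}
For any surface $M$ in $\Hhyp(2g-2)$, the core curves of cylinders span $H_1(M;\R)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop: detect} assuming Proposition \ref{prop: span}]
Let $\mathcal K(z)$ be the space of normal vectors at $z$ on which all $\Delta_\alpha$ vanish. These spaces are permuted by $G$.

Suppose $z$ is horizontally periodic and $v\in\mathcal K(z)$. The horizontal cylinders give $Nv_y=0$. By \eqref{eq: polynomial}, the vector $P_v(\tau)-v\in\mathcal K(z)$ has the form $(w,0)$. Hence $w$ vanishes on every non-horizontal cylinder. If $\alpha$ is a horizontal cylinder, an affine multi-twist in another periodic direction takes it to a non-horizontal cylinder. The class of the image differs from $\alpha$ by a combination of non-horizontal cylinders. So $w(\alpha)=0$ as well, and $w=0$ by Proposition \ref{prop: span}.

It follows that for any $z\in Z$, every affine multi-twist acts trivially on $\mathcal K(z)$. Two multi-twists in different directions generate a group containing a hyperbolic element. After moving $z$ in its $G$-orbit, we therefore have $t>0$ with $g_t(z,v)=(z,v)$ for all $v\in\mathcal K(z)$. By \eqref{eq: Forni}, $g_t$ strictly increases the norm of a nonzero first component, and strictly decreases the norm of a nonzero second component. So $v=0$.
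\end{proof}

Let $\iota$ be the hyperelliptic involution of $M$. The quotient $S=M/\iota$ is a flat sphere. Its cone points are the image of the zero and $2g+1$ points of angle $\pi$, which we call \emph{poles}. A saddle connection $\gamma$ is parallel to $\iota\gamma$, so its image in $S$ is either an arc ending at a pole, or a simple loop avoiding the poles.

By a \emph{good triangle} we mean a Euclidean triangle mapped to $M$ by a local translation, whose sides are saddle connections and whose interior injects into $S$.

\begin{lem}\label{lem: sweep}
Push a saddle connection $PR$ in a transverse direction until it first meets the zero, at a point $R'$. Then $PRR'$ is a good triangle.
\end{lem}

\begin{proof}
The segment, including its endpoints, does meet the zero. Otherwise by recurrence it would sweep out a cylinder, and the boundary of a cylinder consists of saddle connections. We get a map $f$ from a parallelogram of some height $h$ into $M$, with no preimages of the zero other than $P$, $R$ and points of the top side.

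Suppose two interior points of the triangle have the same image in $S$. There is then either a nontrivial translation $\varphi$ with $f\circ\varphi=f$, or a point reflection $\varphi$, centered in the interior of the triangle, with $f\circ\varphi=\iota\circ f$. By convexity the identity holds wherever both sides are defined.

If two translates of a triangle overlap, a vertex of one is a non-vertex point of the other. This would be a forbidden preimage of the zero. So $\varphi$ is a reflection. If its center is at height less than $h/2$, then $\varphi(P)$ or $\varphi(R)$ is a point of the parallelogram at height in $(0,h)$. Otherwise $\varphi(R')$ is a non-vertex point of the triangle. Both are forbidden.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: span}]
Call two poles \emph{linked} if they are joined by a geodesic arc avoiding the other cone points. Such an arc lifts to the core curve of a cylinder. Consider the equivalence relation generated by linking. The group $H_1(M;\Z/2\Z)$ is the group of even subsets of the poles, with the lift of an arc corresponding to its pair of endpoints. So it suffices to show that all poles are equivalent.

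The images in $S$ of the sides of a good triangle meet only at the zero. To each side we attach the set of poles \emph{beyond} it. For an arc this is its endpoint. For a loop it is the set of poles in the complementary disc not containing the triangle, which is nonempty by Gauss--Bonnet. These three sets partition the poles.

Let $PQR$ be a good triangle whose side $PR$ projects to a loop. Apply Lemma \ref{lem: sweep} to $PR$, pushing in the direction from $Q$ to the midpoint of $PR$. The quadrilateral $PQRR'$ is strictly convex. Its interior injects into $S$, since its two halves lie on opposite sides of the loop. So $QR'$ is also a saddle connection projecting to a loop. Let $E_1,E_2,E_3,E_4$ be the nonempty sets of poles beyond $PR'$, $R'R$, $RQ$, $QP$. The two diagonals show that
\begin{equation}\label{eq: discs}
\text{$E_1\cup E_2$, \ $E_2\cup E_3$, \ $E_3\cup E_4$ \ are sets of poles of discs,}
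\end{equation}
where by a \emph{disc} we now mean one side of a saddle connection loop.

We show by induction on the number of poles that the poles in a disc $D$ are equivalent. By Lemma \ref{lem: sweep} there is a good triangle $PQR$ in $D$ with $PQ=\partial D$. If both other sides project to arcs, then $D$ contains two poles, and the segment between the midpoints of these sides links them. Otherwise we may assume that $PR$ projects to a loop. The poles of $D$ are then $E_1\cup E_2\cup E_3$, and they are equivalent by \eqref{eq: discs} and the induction hypothesis.

Finally, take any good triangle. Since there are more than three poles, one of its sides projects to a loop. By \eqref{eq: discs}, all poles are equivalent.
\end{proof}

\section{Tremors in the remaining components}
In this section we prove Theorem \ref{thm: converse}. Now $\HH$ may be any component.

\subsection{A criterion}
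Let $q_0$ be saddle connection free, and let $E\subset M_{q_0}$ be invariant under the horizontal flow. The restriction of $dy$ to $E$ is a transverse measure. Denote its cohomology class by $\beta_E$. By \cite[\S4]{CSW}, the tremors $\trem_{s\beta_E}(q_0)=q_0+s\beta_E$ are defined for all $s$, and have the same horizontal foliation as $q_0$. By a theorem of Katok (see \cite[Prop.~2.4]{CSW}), distinct transverse measures on $M_{q_0}$ have distinct classes in absolute cohomology. Hence
\begin{equation}\label{eq: Katok}
0<\operatorname{area}(E)<1\ \implies\ \beta_E\notin\R y_{q_0}\ \text{ in } H^1(M_{q_0};\R).
\end{equation}

\begin{lem}\label{lem: criterion}
Suppose $q_0$ belongs to a closed $G$-invariant set $\LL\subset\HH$. Suppose $V\subset H^1(M_{q_0};\R)$ is a subspace which contains $x_q$ for all $q\in\LL$ near $q_0$, and does not contain $\beta_E$. Then Theorem \ref{thm: converse} holds for $\HH$.
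\end{lem}

\begin{proof}
For small $s\ne0$, the surface $q=\trem_{s\beta_E}(q_0)$ is saddle connection free and is not in $\LL$. The set $\overline{Gq_0}\subset\LL$ is the support of a $U$-ergodic invariant measure, and the tremor is absolutely continuous. By \cite[Thm.~1.5(ii)]{CSW}, no surface in the nonempty relatively open set $\overline{Uq}\sm\overline{Gq_0}$ is horizontally uniquely ergodic.

For the last assertion of the theorem, recall that uniquely ergodic surfaces are dense in every $G$-orbit \cite{KMS}, and that real Rel preserves the horizontal foliation.
\end{proof}

\subsection{Invariant sets from square-tiled surfaces}
We obtain $q_0$ and $E$ by a variant of the slit construction of Masur and Smillie \cite[\S3]{MT}. The recutting below is related to the staircase moves of \cite{DU}.

Let $O$ be a square-tiled surface. Its \emph{graph} has a vertex for each row and each column, and an edge for each square. Let $\sigma$ be an automorphism of the graph, of order one or two, taking rows to rows. Let $F$ be a $\sigma$-orbit of squares, and let $V_F$ be the set of its vertices. We assume that every square joining two vertices of $V_F$ is in $F$. Finally, let $\pi:\tilde O\to O$ be a covering of square-tiled surfaces of degree $d\ge1$.

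Given positive functions $\xi,\eta$ on the vertices, replace each square in row $e$ and column $f$ by a parallelogram, with $(\xi_f,\eta_f)$ in place of the horizontal sides and $(-\xi_e,\eta_e)$ in place of the vertical sides. Its area is $\xi_e\eta_f+\xi_f\eta_e$. Call the resulting surface $O(\xi,\eta)$, and its cover $\tilde O(\xi,\eta)$. Up to scaling, the latter lies in the same component as $\tilde O$.

\begin{lem}\label{lem: tiling}
Let $Q$ be a connected component of the subgraph $\pi^{-1}(F)$ of the graph of $\tilde O$. There are $\sigma$-invariant $\xi^k,\eta^k$, $k\geq 0$, such that:
\begin{itemize}
\item[(i)] the $O(\xi^k,\eta^k)$ are tilings of one surface, and the $\tilde O(\xi^k,\eta^k)$ are their lifts to one saddle connection free surface $M$ of area one;
\item[(ii)] the parallelograms of the $k$-th tiling which are not over $F$ have total area $O(2^{-k})$;
\item[(iii)] the unions $R_k\subset M$ of the parallelograms corresponding to $Q$ converge in measure to a set $E$ invariant under the horizontal flow.
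\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1. Recutting.}
Let $S_k$ be the set of rows for odd $k$, and the set of columns for even $k$. Let $C=1+d!\,|O|$, where $|O|$ is the number of squares. For $k\ge1$ and $e\in S_k$, put $n_e=d!\,C2^k$ if $e\in V_F$, and $n_e=d!$ otherwise. Define a matrix $A_k$ by
\[
(A_k\xi)_e=\xi_e+n_e\sum_{f\sim e}\xi_f\quad(e\in S_k),\qquad (A_k\xi)_e=\xi_e\quad(e\notin S_k),
\]
where the sum has one term for each square in $e$.

The parallelograms of $e\in S_k$ form an annulus. Its universal cover is the region between a periodic broken line and its translate by the common side vector of these parallelograms. Subtracting $n_e$ times the period from this vector gives another tiling of the same annulus, with the same gluings. Therefore
\begin{equation}\label{eq: recut}
O(\xi,A_k\eta)=O(A_k\xi,\eta).
\end{equation}
Since $d!$ divides $n_e$, the same holds for $\tilde O$.

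\medskip
\textbf{Step 2. Choosing the data.}
Let $\xi^0\equiv1$ and $\xi^k=A_k\xi^{k-1}$. We claim that for $k\geq1$, $\xi^k$ takes its maximum on $V_F\cap S_k$, and its other entries are at most $2^{-k}\max\xi^k$. Indeed, by induction the entries on $V_F\cap S_k$ are at least $C2^k\max\xi^{k-1}$, and the others are at most $C\max\xi^{k-1}$.

For large $n$, let $\eta^n$ be constant and define $\eta^{k-1}=A_k\eta^k$ for $k\le n$. The same argument shows that for $k<n$, $\eta^k$ takes its maximum on $V_F\cap S_{k+1}$, and its other entries are at most $2^{-k}\max\eta^k$. Normalize $\max\eta^0=1$ and let $n\to\infty$ along a subsequence. We get nonzero nonnegative vectors $\eta^k$, for all $k$, with the same properties. They are positive, because the graph is connected and so long products of consecutive $A_k$ are positive matrices.

By \eqref{eq: recut}, the $\tilde O(\xi^k,\eta^k)$ are all the same surface $M$. We rescale the $\eta^k$ so that its area is one. The area of a parallelogram over $F$ is at least $\max\xi^k\max\eta^k$, so this product is at most $1$. Every other parallelogram then has area at most $2^{1-k}$, proving (ii).

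\medskip
\textbf{Step 3. The horizontal flow.}
Each entry of $\xi^k$ increases by at least $1$ every two steps. So $\min\xi^k\to\infty$ and $\max\eta^k\to0$. A rightward horizontal separatrix begins at the leftmost corner of a parallelogram, and stays in its interior for a length at least $\min\xi^k$. Hence there are no horizontal saddle connections, proving (i).

The sets $R_{k-1}$ and $R_k$ both lie in the union of the annuli over $S_k$ which meet $Q$. Since $Q$ is a component of $\pi^{-1}(F)$, (ii) shows that each of them fills this union up to area $O(2^{-k})$. So $R_k$ converges in measure to a set $E$. Flowing horizontally for time $s$ changes $R_k$ by a set of area $O(|s|\max\eta^k)$. So $E$ is invariant.
\end{proof}

By (ii), the area of $E$ is the proportion of the squares of $\pi^{-1}(F)$ which lie in $Q$.

\subsection{The three cases}

\begin{proof}[Proof of Theorem \ref{thm: converse}]
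We use the Kontsevich--Zorich classification of components by hyperellipticity and spin parity \cite{KZ}. In each case we take $q_0$ and $E$ from Lemma \ref{lem: tiling}, and check the hypotheses of Lemma \ref{lem: criterion}.

\medskip
\textbf{Case 1. $\HH\subset\HH(k_1,\dots,k_n)$ with $n\ge2$.}
Take a square-tiled surface $Y$ in $\HH(k_1+k_2-2,k_3,\dots,k_n)$, where a zero of order $0$ is a marked point. Break up the first zero into points of orders $k_1-1$ and $k_2-1$, joined by a short segment of slope one, with the first of them remaining over the origin of $\R^2/\Z^2$. Slit $Y$ along this segment and glue it crosswise to a square torus slit along the same vector. See \cite{EMZ,KZ} for these surgeries. The result lies in $\HH(k_1,\dots,k_n)$.

If all $k_i$ are even, the spin parity of the result is opposite to that of $Y$, as one sees using a symplectic basis avoiding the surgery. In $\HH(g-1,g-1)$, the result lies in the hyperelliptic component exactly when $Y$ is hyperelliptic. Indeed, the involutions of the two pieces can be combined, and conversely hyperellipticity passes to $Y$ as the slit shrinks. So by \cite{KZ}, varying $Y$ gives every component except $\HH^{\mathrm{odd}}(2,2)$. For that component we glue three slit tori cyclically.

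In all cases we obtain a connected cover of $\R^2/\Z^2$, of some degree $d$, which is branched over the endpoints of a segment and disconnected over the complement of the segment. Stretch the segment until it runs from $(0,0)$ to $(\frac12,\frac12)$. We get a square-tiled cover $\tilde O$ of the $2\times2$ torus $O$. Let $\sigma$ be trivial and let $F$ be the square $[\frac12,1]^2$. Its row and column avoid the segment, so $\pi^{-1}(F)$ is disconnected and $0<\operatorname{area}(E)<1$.

Let $\LL$ be the set of $q$ for which $d\cdot x_q\wedge y_q$ is an integral element of $\bigwedge^2H^1(M_q;\R)$. It is closed and $G$-invariant, and it contains $q_0$. On $\LL$ the plane $V=\spa(x_q,y_q)$ is locally constant. Since $\omega(\beta_E,y_{q_0})=0$, \eqref{eq: Katok} shows that $\beta_E\notin V$.

\medskip
\textbf{Case 2. $\HH=\Hhyp(2g-2)$ and $2g-1=d(2r-1)$ with $d,r>1$.}
Reduction modulo $2r-1$ defines a covering $\pi:O_{2g-1}\to O_{2r-1}$ of degree $d$. Let $\sigma$ be trivial and let $F$ be the square $1$. No two of its preimages share a row or a column, so $Q$ is a single square. Therefore $E$ contains exactly one point of almost every fiber of $\pi$.

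Let $\LL$ be the set of degree $d$ translation covers of surfaces in $\HH(2r-2)$, and let $V$ be the image of $\pi^*$. Averaging over fibers is a projection onto $V$, and it sends $\beta_E$ to $y_{q_0}/d$. So $\beta_E\notin V$ by \eqref{eq: Katok}.

If a sequence in $\LL$ converges, the base surfaces stay in a compact set, and a subsequence of the covering maps converges to a covering map. So $\LL$ is closed. Moreover a surface in $\LL$ has only one such covering map, up to isomorphism. Indeed the map is totally ramified at the zero, so a meromorphic function descends to the base exactly when its germ at the zero is invariant under the rotation of order $d$. It follows that $x_q\in V$ for all $q\in\LL$ near $q_0$.

\medskip
\textbf{Case 3. $\HH$ is a non-hyperelliptic component of $\HH(2g-2)$.}
Here we take $d=1$. We first construct square-tiled surfaces $O$ in $\HH(2g-2)$, with an involution $\iota$ of derivative $-\mathrm{Id}$ whose quotient has genus $h$. We need $h=1$ for $g\ge3$, and $h=2$ for $g\ge4$.

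For $(g,h)\neq(4,2)$, let the graph of $O$ be the tree with one trivalent vertex and arms of lengths $2h$, $2h$ and $2g-1-4h$. This tree has a perfect matching, so its $2g$ core curves have a nonsingular intersection matrix. As there are only $2g-1$ squares, $O$ lies in $\HH(2g-2)$. The symmetry $\sigma$ exchanging the equal arms reverses the cyclic order at each vertex, so it is realized by an involution $\iota$ with derivative $-\mathrm{Id}$. It acts on core curves by $e\mapsto-\sigma(e)$. The invariant homology thus has dimension $2h$, as required. Let $F$ consist of the last edges of the two equal arms.

For $(g,h)=(4,2)$, take eight squares, glued to the right by the permutation $(5\,1\,2)(3\,4\,6)$ and upward by $(3\,1\,7)(8\,4\,2)$. The commutator is a $7$-cycle, so $O$ lies in $\HH(6)$. The permutation $\sigma=(1\,4)(2\,3)(5\,6)(7\,8)$ conjugates both permutations to their inverses, and so defines $\iota$. It preserves no row or column, so $\iota$ fixes only the two vertices of the tiling, and $h=2$. Let $F=\{7,8\}$.

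An involution with derivative $-\mathrm{Id}$ acts near the zero as rotation by half the cone angle. So a surface in $\HH(2g-2)$ has at most one, and $O$ is not hyperelliptic. The quotient quadratic differential has a zero of order $2g-3$ and $2g+1-4h$ poles. By Lanneau's formula \cite[Thm.~1.2]{La}, the spin parity of $O$ is $\lfloor|n_{+}-n_{-}|/4\rfloor \bmod 2$, where $n_\pm$ is the number of singularities of order $\pm1 \bmod 4$. This equals $\lceil g/2\rceil-h \bmod 2$. Hence every non-hyperelliptic component contains one of these surfaces.

Let $\LL$ be the closed $G$-invariant set of surfaces in $\HH$ having an involution with derivative $-\mathrm{Id}$. It contains $q_0$, because the data in Lemma \ref{lem: tiling} are $\sigma$-invariant. Let $V=\{w:\iota^*w=-w\}$. By uniqueness of the involution, $x_q\in V$ for all $q\in\LL$ near $q_0$. Up to a null set, $\iota(E)$ is the complement of $E$. So $-\iota^*\beta_E=y_{q_0}-\beta_E$, and $\beta_E\notin V$ by \eqref{eq: Katok}.
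\end{proof}

\begin{thebibliography}{EMaMo}

\bibitem[Ap]{Ap} P. Apisa, \emph{$\mathrm{GL}_2\R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. 167 (2018); arXiv:1508.05438.

\bibitem[BSW]{BSW} M. Bainbridge, J. Smillie and B. Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\HH(1,1)$}, Mem. Amer. Math. Soc. 280 (2022).

\bibitem[CW]{CW} K. Calta and K. Wortman, \emph{On unipotent flows in $\HH(1,1)$}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem[CK]{CK} J. Chaika and O. Khalil, \emph{Veech surfaces and expanding twist tori on moduli spaces of abelian differentials}, arXiv:2507.09775.

\bibitem[CKS]{CKS} J. Chaika, O. Khalil and J. Smillie, \emph{On the space of ergodic measures for the horocycle flow on strata of abelian differentials}, arXiv:2104.00554.

\bibitem[CSW]{CSW} J. Chaika, J. Smillie and B. Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv:2004.04027.

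\bibitem[CWY]{CWY} J. Chaika, B. Weiss and F. Ygouf, \emph{Horocycle dynamics in rank one invariant subvarieties I: weak measure classification and equidistribution}, arXiv:2301.12419.

\bibitem[DU]{DU} V. Delecroix and C. Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, Geom. Dedicata 176 (2015).

\bibitem[EMaMo]{EMaMo} A. Eskin, J. Marklof and D. W. Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[EMS]{EMS} A. Eskin, H. Masur and M. Schmoll, \emph{Billiards in rectangles with barriers}, Duke Math. J. 118 (2003).

\bibitem[EMZ]{EMZ} A. Eskin, H. Masur and A. Zorich, \emph{Moduli spaces of abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

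\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[F1]{F1} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[F2]{F2} G. Forni, \emph{Limits of geodesic push-forwards of horocycle invariant measures}, arXiv:1908.11037.

\bibitem[He]{He} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936).

\bibitem[HW]{HW} W. P. Hooper and B. Weiss, \emph{Rel leaves of the Arnoux--Yoccoz surfaces}, arXiv:1508.05363.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

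\bibitem[La]{La} E. Lanneau, \emph{Parity of the spin structure defined by a quadratic differential}, Geom. Topol. 8 (2004).

\bibitem[Li]{Li} K. Lindsey, \emph{Counting invariant components of hyperelliptic translation surfaces}, Israel J. Math. 210 (2015).

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989.

\bibitem[MT]{MT} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat structures}, in: Handbook of dynamical systems, Vol. 1A, North-Holland, 2002.

\bibitem[MW]{MW} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem[Ng]{Ng} D.-M. Nguyen, \emph{Parallelogram decompositions and generic surfaces in $\Hhyp(4)$}, Geom. Topol. 15 (2011).

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

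\bibitem[SW]{SW} J. Smillie and B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004).

\bibitem[St]{St} A. Str\"ombergsson, \emph{On the uniform equidistribution of long closed horocycles}, Duke Math. J. 123 (2004).

\bibitem[Ve]{Ve} W. A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem[Wr]{Wr} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
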